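\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{question}[lemma]{Question}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\h}{\mathbb H}
\newcommand{\rs}{\hat{\mathbb C}}
\newcommand{\PP}{\mathcal P}
\newcommand{\NN}{\mathcal N}
\newcommand{\ML}{\mathcal{ML}}
\newcommand{\PSL}{\operatorname{PSL}(2,\mathbb C)}
\newcommand{\SL}{\operatorname{SL}(2,\mathbb C)}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Fix}{\operatorname{Fix}}

\begin{document}

\title[Grafting with arbitrary holonomy]{$2\pi$-grafting and complex projective structures with arbitrary holonomy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
On a closed oriented surface of genus at least four, any two complex projective structures with the same holonomy are related by finitely many $2\pi$-graftings and ungraftings. Nothing is assumed about the holonomy. This settles the Grafting Conjecture of Gallo, Kapovich and Marden in these genera. Baba had proved it locally, and for purely loxodromic holonomy.
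\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $S$ be a closed oriented surface of genus $g\ge2$. A \emph{(complex) projective structure} on $S$ is an atlas with values in $\rs$ and M\"obius transition maps. It is encoded by a \emph{holonomy} $\rho\colon\pi_1(S)\to\PSL$ and a $\rho$-equivariant \emph{developing map} $\tilde S\to\rs$. A representation is a holonomy exactly when it is nonelementary and lifts to $\SL$ \cite{GKM}. We study the set $\PP_\rho$ of marked projective structures with holonomy $\rho$.

A loop on a projective surface is \emph{admissible} if its holonomy is loxodromic and its lift develops injectively. \emph{($2\pi$-)grafting} inserts a projective cylinder along such a loop without changing the holonomy, and \emph{ungrafting} is the inverse operation. Two structures are \emph{equivalent} if a finite sequence of these operations leads from one to the other.

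\begin{question}[Grafting Conjecture, {\cite[Problem 12.1.2]{GKM}}]
Are all structures in $\PP_\rho$ equivalent?
\end{question}

\subsection{Earlier results}
Goldman \cite{G87} gave a positive answer for quasifuchsian holonomy (see also Ito \cite{Ito}), and Baba \cite{B12} treated Schottky holonomy. For arbitrary $\rho$, the main theorems of Baba's paper \cite{B15} give a local answer: two structures are equivalent if their laminations in Thurston coordinates are close. The strongest global result I know is in the sequel \cite{B17}. It proves the conjecture when $\rho(\gamma)$ is loxodromic for every $\gamma\ne1$. This condition is generic, but it excludes every representation with a kernel, an elliptic element or a parabolic element. A version for the thrice-punctured sphere is proved in \cite{BBCR}.

\subsection{Arbitrary holonomy}
We remove both the closeness and the genericity assumptions.

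\medskip\noindent{\bf Theorem A.} (See \S\ref{s:end}.)
{\it Let $g\ge4$. Any two projective structures on $S$ with the same holonomy are equivalent.}
\medskip

The proof does not cover genus two or three, where the conjecture remains open. Unlike \cite{B17}, it does not control the order in which graftings and ungraftings occur.

\subsection{The graph of loxodromic loops}
Let $\NN_\rho$ be the graph whose vertices are the nonseparating loops with loxodromic holonomy. Two of them span an edge if they are disjoint and their union does not separate $S$. Theorem A splits into two statements.

\medskip\noindent{\bf Theorem B.} (See \S\ref{s:B}.)
{\it Let $g\ge4$ and let $\rho$ be a holonomy. There is a surjection from the components of $\NN_\rho$ onto the equivalence classes in $\PP_\rho$.}

\medskip\noindent{\bf Theorem C.} (See \S\ref{s:C}.)
{\it Let $g\ge4$. For every nonelementary $\rho$, the graph $\NN_\rho$ is connected.}

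\subsection{Outline of the proofs}
\emph{Theorem B.} Triangulate the complement of a loxodromic loop $\alpha$ by ideal triangles spiraling to $\alpha$. If no edge collapses under $\rho$, and a balancing condition holds, the triangulation determines an equivalence class, and flips preserve this class (\S\ref{s:build}). The difficulty is that a flip may produce a collapsed edge. We regard the images of ideal vertices as colours and study arcs whose ends have different colours (\S\ref{s:arcs}). Where too few colours occur, a small change of the lamination creates more (Lemma \ref{perturb}).

\emph{Theorem C.} We first join any two vertices that lie in a subsurface of genus two, using two handles outside it. We then pass between such subsurfaces by an exchange argument on fixed point sets.

Several ingredients are borrowed. The strategy of moving through laminations by iterated grafting, and then applying the local theorem, is Baba's \cite{B17}. Spiraling triangulations are Thurston's \cite{Th}. Their cross-ratio coordinates \cite{FG} were used to build projective structures on punctured surfaces by Gupta \cite{Gu}, and triangulations without collapsed edges were studied by Allegretti and Bridgeland \cite{AB}. The use of handles and Dehn twists to produce loxodromic loops goes back to \cite{GKM}.

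\section{Conventions and notation}

\begin{itemize}
\item From now on $g\ge4$ and $\rho$ is nonelementary: it fixes no point of $\h^3\cup\rs$ and preserves no pair of points of $\rs$. Except in \S\ref{s:C}, it lifts to $\SL$.
\item Loops and arcs are simple and are considered up to isotopy. A loop is \emph{loxodromic} if its holonomy is. A \emph{$p$-arc} has both ends at the puncture $p$. A \emph{handle} is a one-holed torus.
\item A system of disjoint loops or arcs is \emph{nonseparating} if its complement is connected. Equivalently, its members are independent in (relative) homology mod $2$. Two loops or arcs are \emph{adjacent} if they form a nonseparating system.
\item Geodesic laminations are drawn in a fixed hyperbolic metric and converge in the Hausdorff topology. A lamination is \emph{maximal} if its complementary regions are ideal triangles. Limits of maximal laminations are maximal.
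\item Weighted nonseparating loops are dense in the space $\ML$ of measured laminations. So are the laminations whose support is both minimal and maximal.
\end{itemize}

\section{Preliminaries}

\subsection{Thurston coordinates and the local theorem}
We write $C\cong(\tau,L)$ for the Thurston coordinates of $C\in\PP_\rho$, where $\tau$ is a hyperbolic structure and $L\in\ML$. Bending $\tau$ along $L$ gives a $\rho$-equivariant pleated surface. A lamination is \emph{realized} if it contains the pleating locus of some $\rho$-equivariant pleated surface. The supremum of the angles at which two laminations cross on $\tau$ is denoted by $\angle_\tau$.

\begin{theorem}[Baba]\label{baba}\
\begin{enumerate}
\item \cite[Theorem C]{B15} Let a $\rho$-equivariant pleated surface have hyperbolic structure $\tau$ and pleating locus $\lambda$. For each $\epsilon>0$ there is $\delta>0$ such that any other one, with data $(\tau',\lambda')$ and $\angle_\tau(\lambda,\lambda')<\delta$, has $\tau'$ within $\epsilon$ of $\tau$.
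\item \cite[Theorem B and its uniform version in \S8.1]{B15} For each compact set $K$ in moduli space there is $\delta>0$ with the following property. If $C\cong(\tau,L)$ and $C'\cong(\tau',L')$ have the same holonomy, $\tau\in K$ and $\angle_\tau(L,L')<\delta$, then $C$ and $C'$ have a common grafting.
\item \cite[Theorem 1.3]{B17} If $C$ is grafted $n$ times along an admissible loop $\ell$, the resulting laminations $L_n$ converge to a measured lamination in which $\ell$ is a leaf of infinite weight. In particular every Hausdorff limit of the supports $|L_n|$ contains $\ell$.
\end{enumerate}
\end{theorem}

\begin{lemma}\label{local}
Let $\lambda$ be a maximal lamination realized by a pleated surface $\Phi$.
\begin{enumerate}
\item There are $R,\epsilon>0$ such that, if every length $R$ segment of a geodesic is $\epsilon$-close to a leaf of $\lambda$, then $\Phi$ maps the geodesic to a uniform quasigeodesic. The endpoints of the image vary continuously with such a geodesic.
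\item There is a neighbourhood $U$ of $\lambda$ such that the structures in $\PP_\rho$ that have an admissible loop in $U$, or have $|L|\subset\lambda$, are all equivalent.
\end{enumerate}
\end{lemma}

\begin{proof}
The map $\Phi$ is $1$-Lipschitz and isometric on leaves. So (1) is the local-to-global principle for quasigeodesics.

Since $\lambda$ is maximal, any lamination containing a member of a small $U$ is close to $\lambda$. By Theorem \ref{baba}(3), each structure in (2) is therefore equivalent to one whose lamination lies in a small neighbourhood of $\lambda$ in the projectivized tangent bundle. Such laminations cross $\lambda$, and each other, at small angles. Theorem \ref{baba}(1) confines their hyperbolic structures to a compact set, and Theorem \ref{baba}(2) applies.
\end{proof}

\subsection{Spiraling triangulations}\label{s:spiral}
Let $M$ be a nonseparating system of one or two loops. Regard $\Sigma=S\setminus M$ as having two punctures for each loop. A \emph{cusp} $v$ is a side of a lift of one of the loops to $\tilde S$. Let $\gamma_v$ be the generator of its stabilizer that runs clockwise around the puncture, and identify $v$ with the attracting point of $\gamma_v$ in $\partial\tilde S$. The two sides of a lift give inverse generators. Straightening an ideal triangulation $\Delta$ of $\Sigma$ then gives a maximal lamination $\lambda(M,\Delta)$ whose closed leaves are $M$.

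For $\alpha\subset M$, let $T_\alpha$ be the Dehn twist that winds curves in the direction in which these leaves spiral. We use a standard fact.

\begin{itemize}
\item[(W)] Suppose a path alternates between arcs of $\Delta$ and crossings of annuli around $M$, each crossing winding at least $n$ times in the spiraling direction. Given $R$ and $\epsilon$, if $n$ is large then every length $R$ segment of its geodesic representative is $\epsilon$-close to a leaf of $\lambda(M,\Delta)$.
\end{itemize}

Say that $\nu\in\ML$ \emph{induces} $\Delta$ if $M$ cuts $\nu$ into arcs whose isotopy classes form $\Delta$. Twisting $\nu$ many times about each loop of $M$ then gives laminations converging to $\lambda(M,\Delta)$. A triangulation is induced exactly when it has positive weights with equal totals at the two punctures of each loop. In that case the inducing laminations form an open set, so they include loops and minimal maximal laminations. Every minimal maximal lamination induces a triangulation.

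If $M$ is a single loop, we call its punctures $p$ and $q$. Every triangle has a side that is a $p$-arc or a $q$-arc. Hence $\Delta$ is induced exactly when it contains both a $p$-arc and a $q$-arc, and we then call it \emph{balanced}.

\subsection{Colours}
Suppose the loops of $M$ are loxodromic. The \emph{colour} of a cusp $v$ is the attracting point of $\rho(\gamma_v)$ in $\rs$. An arc is \emph{good} if the two ends of a lift have different colours, and a triangulation is \emph{good} if all its arcs are. If $\Delta$ is good, then $\lambda(M,\Delta)$ is realized: map each triangle to the ideal triangle spanned by its colours \cite{Th}.

\begin{lemma}\label{colours}
At least three colours occur on the cusps of a lift $\tilde\Sigma$ of $\Sigma$. For some loop of $M$, the colouring of $\tilde\Sigma$ is nonconstant over each of its two punctures.
\end{lemma}

\begin{proof}
A pair of points preserved by $\rho(\pi_1\Sigma)$ would be the fixed pair of each $\rho(\gamma_v)$. Neighbouring lifts of $\Sigma$ would have the same pair, and $\rho$ would be elementary. So there is no invariant pair, and the first assertion follows from the second.

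Suppose the colouring is constant over some puncture. Then $\rho(\pi_1\Sigma)$ has a fixed point $x$, which is unique. Give a puncture the sign $+$ if its colour is $x$, and $-$ otherwise. The colouring is nonconstant over the punctures with sign $-$. The logarithm of the modulus of the multiplier at $x$ is a homomorphism, so the signed translation lengths of the punctures sum to zero. If each loop had opposite signs at its two punctures, neighbouring lifts of $\Sigma$ would have the same fixed point, and $\rho$ would be elementary. So some loop has equal signs. As the sum vanishes, some loop has two signs $-$.
\end{proof}

\section{Projective structures built from triangulations}\label{s:build}

\begin{proposition}\label{build}
Let $\alpha\in\NN_\rho$ and let $\Delta$ be a good balanced triangulation of $\Sigma=S\setminus\alpha$. Some $C\in\PP_\rho$ has admissible loops converging to $\lambda(\alpha,\Delta)$.

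If a good triangulation $\Delta'$ differs from $\Delta$ by a flip, and $\Delta\cap\Delta'$ contains a $p$-arc and a $q$-arc, then one structure $C$ has this property for both.
\end{proposition}

\begin{proof}
\emph{Step 1: triangles and crescents.}
The colours of a lifted triangle lie in positive order on the boundary of a unique round disk. Take the ideal triangle that they span in the Poincar\'e metric of this disk. For an edge $e$, normalize its colours to be $0,\infty$, with $1$ the third colour of the triangle on its right and $-X_e$ that of the triangle on its left. Choose $w_e\ge0$ congruent to $\arg X_e$ modulo $2\pi$. Between the two ideal triangles insert a crescent of angle $w_e$, that is, an immersed sector with vertices $0$ and $\infty$. This gives a projective structure on $\Sigma$ with holonomy $\rho|\pi_1\Sigma$.

If the flip replaces $e$ by $e'$, then $X_{e'}=1/X_e$. Exchanging $\Delta$ and $\Delta'$ if necessary, we choose $w_e\in[0,\pi]$. Each of the two triangles next to $e$ lies in a quadrant. Together with the crescent they lie in an open sector of angle $\pi+w_e\le2\pi$, so this quadrilateral develops injectively. All other weights are taken positive.

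\emph{Step 2: balancing.}
Put $z_e=\log|X_e|+iw_e$. Let $\omega_p$ and $\omega_q$ be the sums of the $z_e$ over the edge ends at $p$ and at $q$. If the colour of a cusp $v$ over $p$ is placed at $\infty$, then $\rho(\gamma_v)$ has linear part $\exp\omega_p$, and likewise for $q$. Thus $\operatorname{Re}\omega_p>0$ and $\omega_p-\omega_q\in2\pi i\Z$.

In fact $\omega_p-\omega_q\in4\pi i\Z$. To see this, note that every $z\in\C^\Delta$ defines a representation of the free group $\pi_1\Sigma$ with cross-ratios $\exp z_e$. Lift this family continuously to $\SL$. The peripheral traces are $2\epsilon_p\cosh(\omega_p/2)$ and $2\epsilon_q\cosh(\omega_q/2)$ for constant signs $\epsilon_p,\epsilon_q$, whose product does not depend on the lift. The two traces agree for any lift that extends to $\pi_1S$. A real $z$ with $\omega_p=\omega_q\neq0$ gives the restriction of a fuchsian representation of $\pi_1S$, which lifts. So $\epsilon_p=\epsilon_q$. Since $\rho$ lifts too, its parameters satisfy $\cosh(\omega_p/2)=\cosh(\omega_q/2)\ne0$, which proves the claim.

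Adding $2\pi$ to the weight of a $p$-arc adds $4\pi i$ to $\omega_p$ alone, and similarly for $q$. Using unflipped arcs, we arrange $\omega_p=\omega_q=:\omega$. The real and imaginary parts of $\omega$ are positive.

\emph{Step 3: closing up.}
Let $v,v'$ be the two sides of a lift of $\alpha$. Choose a coordinate $\zeta$ on $\rs$ in which their colours are $\infty$ and $0$. Near $v$ the triangles and crescents are half-strips and sectors. In the coordinate $z=\log\zeta$ they fit together without overlap, and $\gamma_v$ acts by $z\mapsto z+\omega$. Put $\eta(z)=-\operatorname{Im}(z/\omega)$. For large $R$, the puncture has the neighbourhood $\{\eta(z)>R\}/\omega\Z$, with developing map $e^z$. The same holds at $v'$, with a coordinate $z'$ and developing map $e^{-z'}$.

Set $z'=-z-2\pi ik$ with $k\in\Z$. Then
\[
\eta(z)+\eta(z')=2\pi k\operatorname{Re}\omega/|\omega|^2 .
\]
For large $k$, the inequalities $\eta(z)\ge R$ and $\eta(z')\ge R$ therefore define a strip. Remove the two neighbourhoods and insert the quotient of this strip by $\omega\Z$. Doing so equivariantly at all lifts of $\alpha$ produces a $\rho$-equivariant developing map on $\tilde S$, hence a structure $C\in\PP_\rho$.

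\emph{Step 4: admissible loops.}
Let $\delta$ be a loop inducing $\Delta$ or $\Delta'$. Draw its arcs disjointly on $\Sigma$, each inside one triangle or inside the quadrilateral of Step 1, and ending in geodesic rays. Each develops to an embedded arc with distinct endpoints.

Truncate these arcs where they enter the neighbourhoods of Step 3. Through each point of truncation draw the circle $|\zeta|=\text{const}$ of the corresponding cusp. If $R$ was chosen large, the two circles of each arc are disjoint and the developed truncated arc lies between them. One $R$ serves for both triangulations.

Join the truncated arcs across the cylinder by disjoint straight segments, so as to form $T_\alpha^n\delta$. For large $n$ these segments are nearly parallel to $\omega$, so $|\zeta|$ increases strictly along each, from the side of $v$ to that of $v'$. Along a lift of $T_\alpha^n\delta$ the circles thus form a nested sequence. Each region between consecutive circles contains just one piece of the developed curve, an embedded arc or spiral. So the lift develops injectively. Its holonomy shifts the nested sequence and is therefore loxodromic. Hence $T_\alpha^n\delta$ is admissible for all large $n$.
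\end{proof}

By Lemma \ref{local}(2), the equivalence class of $C$ depends only on $\alpha$ and $\Delta$. We denote it by $c(\alpha,\Delta)$. It is unchanged by the flips in Proposition \ref{build}.

\begin{corollary}\label{stable}
Suppose $\lambda(\alpha_n,\Delta_n)\to\lambda$, where the $\Delta_n$ are balanced and $\lambda$ is realized. For large $n$, the loop $\alpha_n$ is loxodromic, $\Delta_n$ is good, and $c(\alpha_n,\Delta_n)$ is the class associated with $\lambda$ by Lemma \ref{local}(2).
\end{corollary}

\begin{proof}
By Lemma \ref{local}(1), the leaves of $\lambda(\alpha_n,\Delta_n)$ map to quasigeodesics. So $\alpha_n$ is loxodromic, and the endpoints of these quasigeodesics are the colours of the cusps. In particular $\Delta_n$ is good. The last assertion holds once $\lambda(\alpha_n,\Delta_n)$ is in the interior of $U$.
\end{proof}

\section{Arcs on coloured surfaces}\label{s:arcs}

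Let $F$ be a connected surface of finite type with \emph{marked points}, which are punctures or boundary points. Some punctures and boundary circles may be unmarked. A \emph{colouring} is a $\pi_1F$-invariant partition of the lifts of the marked points. Arcs end at marked points, and good arcs are defined as before. Cutting along arcs gives new coloured surfaces.

Marked boundary points are \emph{corners}, and the boundary segments between them are \emph{sides}. A corner is an \emph{ear} if the two neighbours of a lift have different colours. We call $F$ \emph{bordered} if all marked points are corners and all sides are good. Its \emph{rank} is then $2\operatorname{genus}(F)+b-1$, where $b$ counts the boundary circles with corners. Cutting along a nonseparating arc lowers the rank by one.

We use Harer's theorem \cite{Har}, in the form of \cite[Theorem 4.8]{W}. Given two disjoint nonempty finite sets of boundary points, together meeting $b$ boundary circles, the complex of nonseparating systems of arcs from one set to the other is $(2\operatorname{genus}(F)+b-3)$-connected.

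\subsection{Bordered surfaces}
For four colours the next lemma goes back to Gravier and Payan \cite{GP}.

\begin{lemma}\label{polygon}
A bordered polygon with at least three colours has a good triangulation. If it has at least four colours, any two good triangulations are joined by flips through good triangulations.
\end{lemma}

\begin{proof}
Suppose some colour occurs only at one corner $x$. The fan at $x$ is good, and flips that increase the valence of $x$ lead to it from any good triangulation.

Otherwise each colour occurs at least twice. There is an ear, since the colours do not alternate, and cutting it off loses no colour. Existence follows by induction. With four colours there are at least eight corners. Each triangulation cuts off two nonconsecutive ears, so two given triangulations cut off ears $x$ and $x'$ that are equal or nonconsecutive. Removing both leaves at least three colours, so some good triangulation cuts off both. By induction it is joined to each of the given ones.
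\end{proof}

\begin{lemma}\label{bordered}
A bordered surface of positive rank contains a good nonseparating arc. If the rank is at least two, any two such arcs are joined by a chain of such arcs with consecutive terms adjacent.
\end{lemma}

\begin{proof}
Fix a side $t$, with ends $t_0$ and $t_1$. Let $a$ be a nonseparating arc from the midpoint of $t$ to a corner. Sliding its initial point to $t_i$ gives disjoint arcs $a_0,a_1$, and at least one is good. This proves existence.

Let the rank be at least two. It suffices to find chains with consecutive terms disjoint. Indeed, if two good nonseparating arcs together separate, one of the resulting surfaces has positive rank, and a good nonseparating arc in it is adjacent to both.

Every good nonseparating arc is disjoint from $a_0$ and $a_1$ for some $a$ as above. By Harer's theorem it remains to connect the good slides of two adjacent arcs $a,b$ issuing from the midpoint. Say $a$ leaves on the side of $t_0$. Among the four slides only $a_1$ and $b_0$ cross. So we are done unless neither $a_0$ nor $b_1$ is good. In that case the far ends of $a$ and $b$ have the colours of $t_0$ and $t_1$. Then $a^{-1}b$ is good, nonseparating, and disjoint from $a_1$ and $b_0$.
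\end{proof}

\subsection{Punctured surfaces}
Two disjoint $p$-arcs are \emph{linked} if their ends alternate around $p$. Linked arcs are adjacent.

\begin{lemma}\label{punctured}
Let $F$ have positive genus and a single marked point, a puncture $p$, with nonconstant colouring. Then good nonseparating $p$-arcs exist, and any two are joined by a chain of such arcs with consecutive terms linked.
\end{lemma}

\begin{proof}
Existence holds because nonseparating simple loops generate $\pi_1F$.

First we connect good $p$-arcs, separating or not, by disjointness, using Hatcher's surgery \cite{Hat}. If $e$ crosses $e'$, surger $e$ along the initial segment of $e'$. The two resulting arcs bound a triangle with $e$, so one of them is good. It misses $e$ and crosses $e'$ fewer times than $e$ does.

Next we remove separating arcs from the chain. By Lemma \ref{bordered}, applied to the complementary surfaces of positive genus, the good nonseparating arcs missing a separating good arc are connected by disjointness. Likewise, two disjoint separating good arcs both miss some good nonseparating arc. So we obtain a chain of nonseparating arcs. As in Lemma \ref{bordered}, consecutive terms can be made adjacent.

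Finally, cutting along two adjacent unlinked arcs creates three boundary circles, two of which have one corner each. An arc joining these two is linked with both given arcs, and sliding one end makes it good.
\end{proof}

Now let $F$ have genus $h\ge2$ and no boundary. Let $p,q$ be punctures over each of which the colouring is nonconstant. An \emph{anchor} is an adjacent pair consisting of a good $p$-arc and a good $q$-arc. A good nonseparating $q$-arc is \emph{live} if the colouring over $p$ is nonconstant on its complement. By Lemma \ref{punctured}, this means that it belongs to an anchor. Live $p$-arcs are defined symmetrically.

\begin{lemma}\label{anchors}
Anchors exist. If $p,q$ are the only punctures, any two live arcs are joined by a chain of live arcs, alternately at $p$ and at $q$, with consecutive terms disjoint. If $h\ge3$, consecutive terms can be chosen to form anchors.
\end{lemma}

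\begin{proof}
Call a nonseparating system of $q$-arcs \emph{live} if the colouring over $p$ is nonconstant on its complement. By van Kampen's theorem:
\begin{itemize}
\item[($*$)] If $\sigma$ is live and the nonseparating system $\sigma\cup e$ is not, every $p$-arc that misses $\sigma$ and crosses $e$ once is good.
\end{itemize}

Let $e$ be a good nonseparating $q$-arc that is not live. By $(*)$ with $\sigma=\emptyset$, every good $q$-arc adjacent to $e$ is live. By Lemma \ref{bordered} these arcs exist and are connected by adjacency. Together with Lemma \ref{punctured}, this shows that live $q$-arcs exist and are connected by adjacency.

Let $e,e'$ be adjacent live $q$-arcs with $e\cup e'$ not live. Lemma \ref{bordered} gives a good $q$-arc $e''$ with $e\cup e'\cup e''$ nonseparating. By $(*)$, a $p$-arc crossing $e'$ once and missing $e\cup e''$ is good. So $e\cup e''$ is live, and so is $e'\cup e''$.

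We may thus assume that consecutive arcs $e,e'$ have live union, and we insert between them a good $p$-arc missing both. If $F\setminus(e\cup e')$ has positive genus, as it does for $h\ge3$, choose this arc nonseparating there. Otherwise choose it to encircle one of the three boundary circles. It is then still nonseparating in $F$.
\end{proof}

\section{The grafting class of a loxodromic loop}

\begin{lemma}\label{extend}
Let $M$ be as in \S\ref{s:spiral}, with loxodromic components.
\begin{enumerate}
\item A nonseparating system of good arcs that meets every puncture of $S\setminus M$ extends to a good triangulation.
\item If $M$ is one loop, every good balanced triangulation contains an anchor.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) By Lemma \ref{bordered} we can add good arcs until the complement is a polygon. Neighbouring lifts of the polygon share a good side. If the polygon had only two colours, so would all of $\tilde\Sigma$, contrary to Lemma \ref{colours}. Apply Lemma \ref{polygon}.

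(2) Fill in the punctures. The complement of the subcomplex spanned by $p$ retracts to the subcomplex spanned by $q$. So the $p$-arcs and the $q$-arcs span subspaces of the homology mod $2$ that are orthogonal complements. Their dimensions sum to $2g-2$. Neither is zero: a separating $q$-arc, for instance, cuts off a surface of positive genus triangulated by $q$-arcs alone. Hence some $p$-arc and some $q$-arc are independent.
\end{proof}

\subsection{Separating colours}
Fix $\alpha\in\NN_\rho$. Let $\sigma$ be a nonseparating system of good arcs in $\Sigma=S\setminus\alpha$ containing an anchor, and let $F$ be $\Sigma$ cut along $\sigma$. Two corners at $p$ are \emph{opposite} if every arc of $\sigma$ that meets $p$ is a $p$-arc whose ends they separate in the cyclic order at $p$. A corner has at most one opposite.

\begin{lemma}\label{perturb}
Let $\Delta,\Delta'$ be good triangulations containing $\sigma$. Suppose $F$ has an ear at $q$. Let $\tilde x,\tilde y$ be lifts to $\tilde F$ of distinct corners at $p$ that are not opposite. There are mapping classes $\phi_n$ such that, for $\rho_n=\rho\circ\phi_{n*}$ and large $n$:
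\begin{enumerate}
\item $\rho_n(\alpha)$ is loxodromic, and the $\rho_n$-colour of each corner of $\tilde F$ converges to its $\rho$-colour;
\item $c(\alpha,\Delta)=c(\alpha,\Delta')$ holds for $\rho_n$ if and only if it holds for $\rho$;
\item $\tilde x$ and $\tilde y$ have different $\rho_n$-colours.
\end{enumerate}
\end{lemma}

By (1), any finite set of inequalities between colours persists, so the lemma can be applied repeatedly. The roles of $p$ and $q$ can be exchanged.

\begin{proof}
Give $\sigma$ positive integer weights with the same total $m$ at $p$ and at $q$. Let $d$ be the total weight of the ends between the two corners. Because $\sigma$ contains an anchor, any positive rational weights on the arcs meeting $p$ extend to such a system, after scaling. Because the corners are not opposite, $d/m$ is a nonconstant function of these weights. So we can arrange that $d/m$ has reduced denominator greater than $2|\sigma|$.

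Take parallel copies of the arcs according to the weights. Join their ends across an annulus $N$ around $\alpha$, with a cyclic shift $j\in\Z$ to be chosen below. This gives a multiloop $\delta$.

Draw the strands of $\delta$ in $N$ vertically, from the side of $p$ up to the side of $q$. Draw $\lambda=\lambda(\alpha,\Delta)$ disjoint from $\delta$ outside $N$. Inside $N$ it consists of $\alpha$ and spirals, and we orient these in the same direction around $N$, so that the spirals rise. Let $\psi$ be the multitwist about $\delta$ that turns them upward at each crossing. Every component of $\psi(\lambda)\cap N$ then runs from the bottom to the top, with bounded winding. Outside $N$, the lamination $\psi(\lambda)$ consists of arcs of $\Delta$.

Put $\phi_n=T_\alpha^n\psi$, lifted so as to fix the core of $\tilde F$. By (W) and maximality, $\phi_n(\lambda)\to\lambda$, and the same holds for $\Delta'$. Corollary \ref{stable} shows that $\phi_n(\alpha)$ is loxodromic and that $c(\phi_n\alpha,\phi_n\Delta)=c(\alpha,\Delta)$, and likewise for $\Delta'$. Changing the marking by $\phi_n$ gives (2).

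Let $v$ be the cusp of $\tilde x$, and $\tilde N$ the corresponding lift of $N$. Normalize $\rho(\gamma_v)$ to be $\zeta\mapsto\Lambda\zeta$ with $|\Lambda|>1$. Number by $\Z$ the ends of arcs on each side of $\tilde N$. Let $E(i)$ be the colour at the far end of the $i$th arc on the top side. Then $E(i+m)=\Lambda E(i)$. The set $J=\{i:E(i-1)\ne E(i)\}$ corresponds to the ears at $q$. So it is nonempty and $m$-periodic, with at most $2|\sigma|$ points per period.

Consider a ray that enters the bottom of $\tilde N$ just before the $i$th strand and spirals to $v$. Its image under $\phi_n$, lifted with the same initial point, leaves $\tilde N$ along the arc numbered $i+j+nm$, and continues as in (W). Let $u_n(i)\in\partial\tilde S$ be its endpoint. The geodesic from the repelling point of $\gamma_v$ to $u_n(i)$ converges to the axis of $\gamma_v$. Its translate by $\gamma_v^{-n}$ converges to the leaf given by the arc $i+j$. Apply Lemma \ref{local}(1) to these geodesics. The image $\xi_n(i)\in\rs$ of $u_n(i)$ satisfies
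\[
\xi_n(i)\to\infty,\qquad \Lambda^{-n}\xi_n(i)\to E(i+j).
\]
If $\tilde x$ has position $x$, its $\rho_n$-colour is $\xi_n(x)$. The first limit applies in the same way to every corner, and proves (1).

For (3) we may assume that $\tilde y$ also has $\rho$-colour $\infty$. Write $\tilde y$ as the translate by some $\gamma\in\pi_1\Sigma$ of a position $y$ on $\tilde N$, where $x-y\equiv\pm d\pmod m$. Then $\rho(\gamma)$ has the form $\zeta\mapsto a\zeta+b$, and the $\rho_n$-colour of $\tilde y$ is $a\xi_n(y)+b$. If this equals $\xi_n(x)$ for infinitely many $n$, the second limit gives $E(x+j)=aE(y+j)$. If that held for every $j$, the set $J$ would be invariant under translation by $d$ as well as $m$. It would then have more than $2|\sigma|$ points per period. So some $j$ gives (3).
\end{proof}

\subsection{Independence of the triangulation}

\begin{proposition}\label{indep}
The class $c(\alpha,\Delta)$ is the same for all good triangulations $\Delta$ containing $\sigma$.
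\end{proposition}

\begin{proof}
We use induction on the rank of $F$, for all $\rho$ at once.

\emph{Rank zero.} The polygon $F$ has at least three colours, so it has an ear, say at $q$. The system $\sigma$ contains an arc from $p$ to $q$, so no corners are opposite. The $p$-arc of the anchor has another arc end on each of its sides, since $F$ is not a monogon. So there are at least four corners at $p$. By Lemma \ref{perturb} we may assume that four of them have distinct colours. Now Lemma \ref{polygon} and Proposition \ref{build} apply.

In positive rank, every triangulation of $F$ contains a nonseparating arc. By induction and Lemma \ref{extend}, each good nonseparating arc $e$ determines a class $c(e)$. We must show that $c(e)$ is constant.

\emph{Rank at least two.} By Lemma \ref{extend}, adjacent good arcs lie in a common good triangulation. Apply Lemma \ref{bordered}.

\emph{Rank one.} Here $F$ is an annulus, and its nonseparating arcs are those that cross it. Label them $(i,j)$ by their ends on the two boundary lines of $\tilde F$, where the second boundary circle has at least two corners. One of $(i,j)$ and $(i,j+1)$ is always good. The arc $(i,j)$ is disjoint from $(i,j+1)$, $(i,j+2)$, $(i+1,j)$ and $(i+1,j+1)$. So it suffices to compare disjoint good crossing arcs $e,e'$.

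They cut $F$ into polygons $Q$ and $R$. If both have at least three colours, a good triangulation contains $e$ and $e'$, and we are done. Suppose $Q$ has only two colours $s_1,s_2$. Then $R$ has at least three. If some good triangulation of $R$ has a diagonal $e''$ crossing $F$, the previous case gives $c(e)=c(e'')=c(e')$.

Otherwise $e$ and $e'$ are two sides of one triangle in a good triangulation of $R$. Let their common vertex $v$ have colour $s_1$, and the other two vertices colours $s_2,s_3$. The neighbours of $v$ lie in two consecutive lifts of $Q$, so they have colours $s_2$ and $s_3$. Thus $v$ is an ear of $F$.

We claim that there are an ear at one puncture and three pairwise nonopposite corners at the other. This is clear if $\sigma$ contains an arc from $p$ to $q$. If it does not, the core of $F$ separates $\Sigma$ into surfaces of genera $h_1,h_2\ge1$ with $h_1+h_2\ge3$. The boundary circles of $F$ have $4h_1$ and $4h_2$ corners, so one has at least eight. It is enough to find an ear on the circle not containing $v$. Without one, its colours alternate between $s_2$ and $s_3$, so it contains no side of $Q$. The other two vertices of the triangle are then $4h_i$ sides apart and have the same colour, a contradiction. The claim follows.

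Let $t$ generate $\pi_1F$, with $\tilde R$ lying between $\tilde Q$ and $t\tilde Q$. By Lemma \ref{perturb} we may assume that, within $t^{-1}\tilde R\cup\tilde Q\cup\tilde R$, lifts of different ones of the three corners have different colours. If $Q$ now has at least three colours, we are done. If not, one of the three corners has no lift in this region with a colour of $\tilde Q$. Its lift $z$ in $\tilde R$ then has a colour occurring on neither $\tilde Q$ nor $t\tilde Q$. Join $z$ to the end of $e$ on the other boundary line. This good arc $e''$ cuts $R$ into two polygons with at least three colours each, so $c(e)=c(e'')=c(e')$.
\end{proof}

\subsection{Proof of Theorem B}\label{s:B}
By Proposition \ref{indep}, each anchor in $S\setminus\alpha$ determines a class. Fix its $q$-arc. Two linked good $p$-arcs in the complement lie with it in a common good triangulation, by Lemma \ref{extend}. So by Lemma \ref{punctured} the class depends only on the $q$-arc. Symmetrically it depends only on the $p$-arc. By Lemma \ref{anchors}, with $h=g-1\ge3$, all anchors give the same class. By Lemma \ref{extend}(2), $c(\alpha,\Delta)$ is therefore independent of $\Delta$. Call it $c(\alpha)$.

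\emph{Adjacent loops have the same class.} Let $\alpha,\alpha'\in\NN_\rho$ be adjacent and put $M=\alpha\cup\alpha'$. By Lemmas \ref{colours} and \ref{anchors}, $S\setminus M$ contains an anchor at the two punctures of one of the loops, say $\alpha'$. Join the two punctures of $\alpha$, in turn, to a side of the anchor, sliding the end of each new arc to a corner so that it is good. Extend these four arcs to a good triangulation $\Delta$ by Lemma \ref{extend}.

Starting from any positive weights, we can equalize the totals at $\alpha$ using the two new arcs, and then those at $\alpha'$ using the anchor. So $\Delta$ is induced by a minimal maximal lamination $\nu$. Let $\Delta_n$ be the triangulation of $S\setminus\alpha$ induced by $T_{\alpha'}^n\nu$. Then
\[
\lambda(\alpha,\Delta_n)=\lim_{k\to\infty}T_\alpha^kT_{\alpha'}^n|\nu|\ \longrightarrow\ \lambda(M,\Delta)\qquad(n\to\infty).
\]
By Corollary \ref{stable}, $c(\alpha)$ is the class associated with $\lambda(M,\Delta)$. The same holds for $c(\alpha')$.

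\emph{Every class occurs.} Let $C\cong(\tau,L)$ be in $\PP_\rho$. Approximate $L$ by minimal maximal laminations, and these by nonseparating loops. This gives a maximal lamination $\lambda\supset|L|$ that is a limit of nonseparating loops $\alpha_n$. It is realized by the bending map of $C$. For any balanced triangulations $\Delta_n$, maximality gives $\lambda(\alpha_n,\Delta_n)\to\lambda$. By Corollary \ref{stable}, $C\in c(\alpha_n)$ for large $n$. \qed

\section{Connectivity of the graph of loxodromic loops}\label{s:C}

For a connected subsurface $W$, let $\Fix(W)\subset\h^3\cup\rs$ be the set of points fixed by $\rho(\pi_1W)$. Here an ideal point counts as fixed only if its horospheres are preserved. This set is everything, a closed geodesic line, a point, or empty. Accordingly put $r(W)=0,1,2$ or $3$. A subsurface containing a loxodromic loop has $r=3$, and $r(S)=3$.

If $r(W)\le2$, let $B\subset\pi_1S$ be the subgroup fixing $\Fix(W)$ pointwise. Colour the lift $\gamma\tilde W$ by the coset $\gamma B$, and treat the circles of $\partial W$ as punctures of $S\setminus W$. An arc is then good exactly when attaching a band along it increases $r$. If $S\setminus W$ is connected, this colouring is nonconstant, since $B\neq\pi_1S$.

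\subsection{Finding loxodromic loops}
The first lemma is known in substance (compare \cite{G03}). Traces are taken in a lift of $\rho$ to $\SL$ over the subsurface in question.

\begin{lemma}\label{handle}
A handle $H$ with $r(H)=3$ contains a nonseparating loxodromic loop.
\end{lemma}

\begin{proof}
Suppose that for every basis $a,b$ of $\pi_1H$, the traces $x,y,z$ of $a,b,ab$ lie in $[-2,2]$. The commutator trace $\kappa=x^2+y^2+z^2-xyz-2$ is independent of the basis. If $\kappa\le2$, the character is an $\operatorname{SU}(2)$ character \cite{G03}. The representation is then conjugate to a unitary one, or to a triangular one with unitary diagonal, so $r(H)<3$.

Let $\kappa>2$. In the closure of the set of these triples, choose one with $|x|$ maximal. The traces $y_n$ of $ba^n$ for this character satisfy
\[
y_{n-1}+y_{n+1}=xy_n,\qquad y_n^2+y_{n+1}^2-xy_ny_{n+1}=\kappa+2-x^2>4-x^2 .
\]
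If $|x|=2$, they are unbounded. Otherwise, up to signs, $x=2\cos\theta$ with $0<\theta\le\pi/2$, and $y_n=A\cos(n\theta+\theta_0)$ with $A>2$. Some $n\theta+\theta_0$ is within $\theta/2$ of $\pi\Z$, and then $|y_n|>2\cos(\theta/2)>|x|$. Both cases contradict maximality.
\end{proof}

\begin{lemma}\label{torus}
Let $Z$ be a two-holed torus with $r(Z)=3$, containing a handle $H$ with $r(H)=2$. Let $y$ be either boundary loop of $Z$. If $y$ is not loxodromic, then $Z$ contains a loxodromic loop that does not separate $Z$.
\end{lemma}

\begin{proof}
Choose a base point on $\partial H$, so that $\pi_1Z$ is generated by $y$ and a standard basis $a,b$ of $\pi_1H$. For each simple nonseparating based loop $k$ in $H$, one of $ky^{\pm1}$ is simple and does not separate $Z$. Suppose the lemma fails. Since $\tr(ky)+\tr(ky^{-1})=\tr k\tr y$, the numbers $\tr(ky)$ are real and bounded. Write $\Fix(H)=\{o\}$.

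If $o\in\h^3$, normalize its stabilizer to be $\operatorname{SU}(2)$. The matrices $a,b$ do not commute, so $1,a,b,ab$ is a real basis of the quaternions. Their trace pairings with $y$ are real, so $y$ is a quaternion. Then $y$ fixes $o$, a contradiction.

If $o=\infty$, then $y$ moves $\infty$, since it is not loxodromic and $r(Z)=3$. So its lower left entry is nonzero. The diagonal entries of $k$ have modulus one, so the upper right entries of the loops $k$ must be bounded. If $\rho(\pi_1H)$ consists of translations, this fails for $ba^n$ or $ab^n$. Otherwise $\partial H$ is a nontrivial translation, and it fails for the conjugates of a rotation $k\in\{a,b\}$ by powers of $\partial H$.
\end{proof}

\subsection{Loops in a subsurface of genus two}

\begin{proposition}\label{genus2}
Let $Y\subset S$ have genus two and one boundary circle. All vertices of $\NN_\rho$ contained in $Y$ lie in one component of $\NN_\rho$.
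\end{proposition}

\begin{proof}
Let $\alpha,\alpha'\subset Y$ be vertices. Choose disjoint handles $H_1,H_2$ outside $Y$.

\emph{Case 1: some $r(H_i)=3$.} By Lemma \ref{handle}, $H_i$ contains a vertex, and it is adjacent to both.

\emph{Case 2: $r(H_1)=r(H_2)=2$.} The surface $F=S\setminus(H_1\cup H_2)$ has genus $g-2\ge2$ and two coloured punctures $p,q$. Both colourings are nonconstant, because $\alpha\subset F$ is loxodromic. For a good nonseparating $p$-arc or $q$-arc $e$, let $Z_e$ be the corresponding handle with a band attached along $e$. By Lemma \ref{torus}, the set $V_e$ of vertices contained in $Z_e$ is nonempty.

If $(e,e')$ is an anchor, every member of $V_e$ is adjacent to every member of $V_{e'}$. So for each live $e$ the set $V_e$ lies in one component, and the two arcs of an anchor give the same component.

If $F$ has genus two, we must also consider disjoint live arcs $e$ at $p$ and $e'$ at $q$ that together separate. They cobound an annulus, so $Z_e$ and $Z_{e'}$ have a common boundary loop $y$. If $y$ is loxodromic, it lies in $V_e\cap V_{e'}$. If not, Lemma \ref{torus} gives adjacent members of $V_e$ and $V_{e'}$.

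By Lemma \ref{anchors}, all live arcs give the same component. Now take the $p$-arc $e$ that runs to $\alpha$, around it, and back. It is good, and it is live because its complement contains $\alpha$. Moreover $\alpha\in V_e$. The same applies to $\alpha'$.

\emph{Case 3: $r(H_1)\le1$, say.} Then $\rho(\pi_1H_1)$ consists of rotations about one axis. If some nonseparating loop in $H_1$ has trivial holonomy, put $\rho'=\rho$. Otherwise the Euclidean algorithm, applied to the rotation angles, gives mapping classes $\psi_n$ supported in $H_1$ such that $\rho\circ\psi_{n*}$ converges to a representation $\rho'$ trivial on $H_1$. A path from $\alpha$ to $\alpha'$ in $\NN_{\rho'}$ is also a path for $\rho\circ\psi_{n*}$ when $n$ is large, and $\psi_n$ fixes its endpoints. So in either case it suffices to work with $\rho'$.

Let $a,b\subset H_1$ cross once, with $\rho'(a)=1$. Cut $S$ along $a$ and cap with disks $D,D'$ to get a closed surface $S'$. On $S\setminus a$ the representation $\rho'$ factors through $\pi_1S'$. Consider the group of mapping classes of $S$ that push $D$ around loops in $S'\setminus D'$. It preserves the holonomy of loops in $S\setminus a$ up to conjugacy. It can change the holonomy of $b$ to $\rho'(b)\rho'(w)$ for any $w\in\pi_1S'$.

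Some such element is loxodromic. If $\rho'(b)=1$, take $w=\alpha$. If $\rho'=\rho$ and none is loxodromic, then $\tr\rho(bw\alpha^n)$ is bounded in $n\in\Z$ for each $w$. So every $\rho(bw)$ exchanges the fixed points of $\rho(\alpha)$, and $\rho$ is elementary, which is false. Thus there is a push $\phi$ with $\phi(b)$ loxodromic. This vertex is adjacent to $\phi(\alpha)$ and $\phi(\alpha')$.

It remains to join $\alpha$ to $\phi(\alpha)$, and likewise for $\alpha'$. The group of pushes is generated by elements fixing $\alpha$ and the push along one simple loop crossing $\alpha$ once. That push moves $\alpha$ to a loop bounding a pair of pants with $\alpha$ and $a$, hence to an adjacent vertex. So the orbit of $\alpha$ is connected in $\NN_{\rho'}$.
\end{proof}

\subsection{Passing between subsurfaces}
For $k=1,2,3,4$, a \emph{$k$-piece} is a subsurface with connected complement that is, respectively, an annulus, a handle, a two-holed torus, or a one-holed surface of genus two. An \emph{extension} of a $k$-piece $W$ is a $(k+1)$-piece obtained by attaching a band to $W$. If $V$ is $S$, or a piece containing an extension of $W$, then $\pi_1V$ is generated by the groups of the extensions of $W$ in $V$. Consequently:
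\begin{itemize}
\item[(G)] If moreover $r(V)>r(W)$, some extension $W'\subset V$ of $W$ has $r(W')>r(W)$.
\end{itemize}

Let $\mathcal X_k$ be the graph of $k$-pieces with $r\ge k$, two being joined by an edge if they have a common extension.

\begin{proposition}\label{pieces}
The graphs $\mathcal X_1,\mathcal X_2,\mathcal X_3$ are connected.
\end{proposition}

\begin{proof}
For $\mathcal X_1$, puncture $S$ once, colour by the cosets of $\ker\rho$, and apply Lemma \ref{punctured}.

Let $k\le2$ and $W\in\mathcal X_k$. By (G), the set $\mathcal E(W)$ of extensions of $W$ that belong to $\mathcal X_{k+1}$ is nonempty. We claim that it lies in one component.

For $k=2$ this follows from Lemma \ref{punctured}, since $W$ and two linked arcs span a $4$-piece. (If $r(W)=3$, give all lifts of $W$ different colours.)

For $k=1$, Harer's theorem joins any two extensions by a chain whose consecutive terms are \emph{neighbours}, meaning that their bands run along adjacent arcs. Neighbours have a common extension. We must bypass the terms $H$ with $r(H)=1$.

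A neighbour of such an $H$ is given by a nonseparating arc $e$ of $S\setminus H$ with one end on each side of $W$. It is in $\mathcal E(W)$ exactly when $e$ is good for the colouring defined by $H$. Neighbours that differ by sliding the ends of $e$ along $\partial H$ lie in a common $3$-piece. Two linked arcs can be slid simultaneously so that each has one end on each side of $W$, and they then give extensions that are neighbours. By Lemma \ref{punctured}, the neighbours of $H$ in $\mathcal E(W)$ therefore lie in one component.

If two consecutive terms have $r=1$, they span a $3$-piece $Z$ with $r(Z)=1$. By (G), some good arc joins the two circles of $\partial Z$. Sliding its ends to opposite sides of $W$ gives a common neighbour in $\mathcal E(W)$. This proves the claim.

Now let $W,W'\in\mathcal X_k$ have a common extension $V$. If $r(V)>k$, then $V\in\mathcal E(W)\cap\mathcal E(W')$. Otherwise (G) gives an extension $V'$ of $V$ with $r(V')>k$. By (G) again, $V'$ contains members of $\mathcal E(W)$ and $\mathcal E(W')$, and these are equal or joined by an edge.

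Finally, each vertex of $\mathcal X_{k+1}$ extends a vertex of $\mathcal X_k$. Indeed, it contains a loop with nontrivial holonomy that does not separate it, and for $k=2$ we apply (G) to the annulus around this loop. So connectivity of $\mathcal X_k$ implies that of $\mathcal X_{k+1}$.
\end{proof}

\begin{proof}[Proof of Theorem C]
Each $Z\in\mathcal X_3$ contains a handle with $r\ge2$. By Lemmas \ref{handle} and \ref{torus} it therefore contains a vertex of $\NN_\rho$. By Proposition \ref{genus2}, all vertices in $Z$ lie in one component, and this component is the same for the two ends of an edge of $\mathcal X_3$. Every vertex of $\NN_\rho$ lies in some $3$-piece, which necessarily has $r=3$. Proposition \ref{pieces} finishes the proof.
\end{proof}

\section{Characterization of $\PP_\rho$}\label{s:end}

\begin{proof}[Proof of Theorem A]
The common holonomy $\rho$ is nonelementary and lifts to $\SL$ \cite{GKM}. By \S\ref{s:B}, the two structures belong to classes $c(\alpha)$ and $c(\alpha')$ for some $\alpha,\alpha'\in\NN_\rho$. Theorem C gives a path from $\alpha$ to $\alpha'$, and $c$ is constant along it.
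\end{proof}

Thus, for $g\ge4$, holonomy gives a bijection from the equivalence classes of projective structures on $S$ to the conjugacy classes of nonelementary representations that lift to $\SL$.

The bound on the genus is used mainly in the applications of Lemma \ref{anchors} and in Proposition \ref{genus2}, which needs two handles outside a subsurface of genus two.

\end{document}
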